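\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\Cr}{\mathrm{cr}}
\newcommand{\CAT}{{\rm CAT(0)}}
\newcommand{\CA}{{\rm CAT(-1)}}
\numberwithin{equation}{section}

\title[Cube complexes are rigid among $\CAT$ spaces]{Cube complexes are determined by their length spectrum among $\CAT$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible, non-positively curved cubical metric on a closed manifold of any dimension is determined by its marked length spectrum among all locally $\CAT$ metrics. The same holds for irreducible cube complexes with no free faces, among all geodesically complete spaces of the same pure dimension. No smooth or polyhedral structure is assumed on the second space. We also obtain a sharp volume inequality and, when links are large, a rigidity theorem for boundary cross ratios that needs no group action.
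\end{abstract}

\maketitle

\section{Introduction.}

Does the cross ratio on the boundary of a non-positively curved space determine the space up to isometry? Beyrer, Fioravanti and Incerti-Medici \cite{BFIM} answered a combinatorial version of this question, in which both spaces are $\CAT$ cube complexes and both carry the $\ell^1$ metric. In this paper we return to the original version. The cube complex keeps its $\CAT$ metric, and it is compared with a $\CAT$ space that has no cell structure at all.

There are two classical forms of the problem. In the presence of a cocompact action, one asks whether the \emph{marked length spectrum}
\[\ell_X(g)=\lim_{k\to\infty}\tfrac1k\, d(x,g^kx)\]
determines $X$. For closed negatively curved manifolds, this is the conjecture of Burns and Katok \cite{BK}. It is known for surfaces \cite{Otal,Croke}, when one metric is locally symmetric \cite{Ham99}, and for nearby metrics \cite{GL}. Singular metrics have mostly been studied in dimension two: on surfaces \cite{HP,DLR,BL,Con}, Fuchsian buildings \cite{CL} and surface amalgams \cite{Wu}. For the $\ell^1$ metric, Beyrer and Fioravanti \cite{BF1,BF2} proved rigidity in all dimensions, within the class of cube complexes.

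Without a group action, one asks whether a cross-ratio preserving bijection of boundaries extends to an isometry. Bourdon \cite{Bou} showed this for rank-one symmetric spaces, within the class of geodesically complete $\CA$ spaces. For two arbitrary proper, geodesically complete $\CA$ spaces, Biswas \cite{Bis} obtained an extension with additive error $\log 2$.

Our main result concerns the first form. From now on, every cube complex carries its $\CAT$ metric. An action is \emph{geometric} if it is proper, cocompact and isometric; on a cube complex, it is also required to be cellular. A space has \emph{pure dimension} $n$ if all its nonempty open sets have dimension $n$.

\begin{thm*}
Let $X\not\simeq\R$ be an irreducible $\CAT$ cube complex of dimension $n\geq1$ with no free faces. Let $Y$ be a proper, geodesically complete $\CAT$ space of pure dimension $n$. If a group $\G$ acts geometrically on $X$ and $Y$ with $\ell_X=\ell_Y$, then $X$ and $Y$ are $\G$--equivariantly isometric.
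\end{thm*}

If $\G$ is hyperbolic, translation lengths are values of the cross ratio, so every equivariant cross-ratio preserving homeomorphism $\partial X\to\partial Y$ extends to an isometry. Since $\CAT$ manifolds are geodesically complete \cite[II.5.12]{BH}, we also obtain the conclusion of the Burns--Katok conjecture for cubical metrics.

\begin{cor*}
Let $M$ be a closed manifold with a non-positively curved cubulation whose universal cover is irreducible. Every locally $\CAT$ length metric on $M$ with the same marked length spectrum as the cubical metric is isometric to it, by an isometry homotopic to the identity.
\end{cor*}

A companion problem asks whether longer closed geodesics force a larger volume \cite{CDS}. For negatively curved surfaces, this was proved by Croke and Dairbekov \cite{CD}. For cubical metrics it holds in all dimensions, with no curvature assumption on the second metric.

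\begin{thmA}
Let $M$ be a closed $n$--manifold with a non-positively curved cubulation. If $g$ is a piecewise Riemannian metric on $M$ with $\ell_g\geq\ell_M$, then $\mathrm{vol}(M,g)$ is at least the number of $n$--cubes of $M$.
\end{thmA}

Our last result concerns the second form of the problem. By a \emph{visibility space} we mean a complete $\CAT$ space in which any two distinct points of the visual boundary are joined by a line. As in \cite{BFIM}, the link $\lk(v)$ is the graph of edges at $v$, two of them being adjacent when they span a square.

\begin{thmB}
Let $X$ and $Y$ be geodesically complete visibility spaces. Suppose that $X\not\simeq\R$ is a finite dimensional cube complex whose vertex links have diameter at least $4$. Then every cross-ratio preserving bijection $\partial X\to\partial Y$ is induced by a unique isometry $X\to Y$.
\end{thmB}

Here neither space has to be locally compact, and nothing is assumed on the dimension of $Y$. Examples are the Davis complexes of hyperbolic right-angled Coxeter groups whose nerve is a closed pseudomanifold of diameter at least $4$.

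\medskip
The proof of the Main Theorem plays the two inequalities $\ell_Y\geq\ell_X$ and $\ell_Y\leq\ell_X$ against each other. The first yields an equivariant map $P\colon Y\to X$ whose cubical coordinates are $1$--Lipschitz (Proposition~\ref{projection}). At most $n$ of them vary at any point, so $P$ stretches a random tangent vector by at most $1$ on average. On the other hand, equality of the spectra prevents $P$ from shortening long geodesics by more than a constant. We show that the average stretch must then be exactly $1$ (Proposition~\ref{average}), and we deduce that $P$ is an isometry.

The existence of $P$ reflects the injectivity of the $\ell^\infty$ metric on $X$ \cite{Mie,Bow}, and our use of it follows Gromov \cite{Gro} and Burago--Ivanov \cite{BI}. On a smooth manifold, the averaging step is Katok's argument with the Liouville measure \cite{Kat}; on a polyhedron, one could use the measure of Ballmann and Brin \cite{BB}. For a general $Y$, we prove a divergence inequality instead. It rests on the structure theory of Lytchak and Nagano \cite{LN}, and on the idea from \cite{KLP} of replacing tangent vectors with pairs of nearby points.

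\medskip
We close with the limits of these results. They do not settle the Burns--Katok conjecture for smooth metrics, since the construction of $P$ needs hyperplanes. We do not know whether the assumptions on irreducibility and dimension in the Main Theorem, or on links in Theorem~B, can be removed. Some assumption on $Y$ is necessary: in a trivalent tree, one can replace each vertex with an equilateral triangle of side $\frac12$ and halve each edge, without changing any translation length or cross ratio.

\section{Preliminaries.}

\subsection{$\CAT$ cube complexes.}

We refer to \cite{BH} for $\CAT$ spaces and to \cite[Section~2]{BFIM} for halfspaces. Let $X$ be a finite dimensional $\CAT$ cube complex. It is geodesically complete if and only if it has no free faces \cite[II.5.10]{BH}.

The complement of a halfspace $\h$ is denoted by $\h^*$. The vertices of $X$ correspond to the \emph{DCC ultrafilters}: choices of one side of each hyperplane such that the chosen sides intersect pairwise and contain no infinite descending chain.

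Each halfspace has a \emph{coordinate} $x_\h\colon X\to[-\frac12,\frac12]$, the signed distance from its hyperplane truncated at $\pm\frac12$. We have $x_{\h^*}=-x_\h$. On a cube, the nonconstant coordinates are the usual Euclidean ones. Summing the differences of coordinates over all hyperplanes gives the $\ell^1$ distance, which bounds the $\CAT$ distance from above.

For vertices $v$ and $w$, let $d_\infty(v,w)$ be the maximal length $k$ of a chain $\h_1\supsetneq\dots\supsetneq\h_k$ of halfspaces containing $w$ and not $v$.

\subsection{Geodesically complete spaces.}\label{GCBA}

Let $Y$ be a proper, cocompact, geodesically complete $\CAT$ space of pure dimension $n$, with Hausdorff measure $\Hm=\Hm^n$. The logarithm $\log_x\colon Y\to T_xY$ to the tangent cone is $1$--Lipschitz, surjective and preserves distances from $x$. We write $v_{xy}$ for the initial direction of $[x,y]$. The point $x$ is \emph{regular} if $T_xY\simeq\R^n$.

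A \emph{book} is a union of $q\geq2$ halfspaces of $\R^n$, its \emph{pages}, glued along their common boundary, its \emph{spine}. A \emph{blow-up} of $Y$ is a pointed Gromov--Hausdorff limit of spaces $(Y,d/r_k,y_k)$ with $r_k\to0$. We need the following facts; see Theorems~1.2--1.6 in \cite{LN} and their local versions there.
\begin{enumerate}
\item[(a)] $\Hm$ is locally finite and positive on open sets, and almost every point is regular. The regular points lie in an open set $U$ that is covered by bi-Lipschitz charts whose coordinates are distance functions. The set $S=Y\setminus U$ has locally finite $\Hm^{n-1}$--measure.
\item[(b)] The tangent cone is a book at $\Hm^{n-1}$--almost every point.
\item[(c)] Every sequence of rescalings as above subconverges, and the measures $\Hm$ converge weakly. Blow-ups are geodesically complete of pure dimension $n$; in particular, they have regular points. If $y_k=p$ for all $k$, the limit is $T_pY$ and the convergence is realised by $\log_p$.
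\end{enumerate}

Geodesic contraction maps $B(x,1)$ onto $B(x,r)$ and is $r$--Lipschitz, so $\Hm(B(x,r))=O(r^n)$ uniformly for $r\leq1$. By the first variation formula, the charts in (a) are differentiable at regular points. Rademacher's theorem then shows that every Lipschitz function $\chi$ satisfies
\[\chi(y)=\chi(x)+\langle\nabla\chi(x),\log_xy\rangle+o(d(x,y))\]
for almost every $x$.

\begin{lem}\label{logs converge}
Let rescalings $Y_k$ converge to a blow-up $Z$, and let regular points $x_k\in Y_k$ converge to a regular point $x\in Z$.
\begin{enumerate}
\item For suitable linear isometries $T_{x_k}Y_k\simeq T_xZ$, the maps $\log_{x_k}$ converge to $\log_x$ uniformly on bounded sets.
\item Let $A\subseteq Z$ be isometric to a closed Euclidean $n$--ball and suppose that $\log_x$ is isometric on $A$. Given $\epsilon>0$ and large $k$, every point of $\log_xA$ at distance $\geq\epsilon$ from its boundary is the image under $\log_{x_k}$ of a point $\epsilon$--close to $A$.
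\end{enumerate}
\end{lem}
\begin{proof}
Let $y_k\to y$ and $z_k\to z$, with $y,z\neq x$. Angles are upper semicontinuous. Extend $[y_k,x_k]$ by one unit to a point $y_k'$, which we can assume to converge to some $y'$. As $x$ is regular,
\[\liminf\angle_{x_k}(y_k,z_k)\geq\pi-\angle_x(y',z)=\angle_x(y,z).\]
Thus the scalar products $\langle\log_{x_k}y_k,\log_{x_k}z_k\rangle$ converge, which gives~(1).

Triangulating $A$ finely and coning along geodesics, we obtain continuous maps $A\to Y_k$ converging to the inclusion. Their compositions with $\log_{x_k}$ converge uniformly to $\log_x|_A$, so (2) follows from Brouwer's theorem.
\end{proof}

The use of duality in the next proof goes back to P.~Thurston \cite{Thu}.

\begin{lem}\label{log injective}
If $x$ is regular and $B(x,r)\subseteq U$, then almost every $w\in T_xY$ with $|w|<r$ has exactly one preimage under $\log_x$.
\end{lem}
\begin{proof}
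Let $N(w)\geq1$ be the number of preimages. By the area formula, the integral of $N$ over the ball of radius $s\leq r$ is at most $\Hm(B(x,s))$. By (c), its average over this ball tends to $1$ as $s\to0$. It therefore suffices to show that $N(tw)\geq N(w)$ whenever $N(w)<\infty$ and $0<t<1$.

If this fails, the geodesics from $x$ to two preimages of $w$ share a point $z\neq x$. The open ball $B=B(x,|w|)$ is a contractible $n$--manifold. Its closed subset $C=\{y\in B\mid z\in[x,y]\}$ is a finite tree with at least two leaves removed, so $H^1_c(C)\neq0$. However, $B\setminus C$ is star-shaped about $x$, and Alexander duality gives $H^1_c(C)\simeq H_{n-1}(B,B\setminus C)=0$.
\end{proof}

For regular $x$, let $j(x,y)$ be the Jacobian of $\log_x$ at $y\in U$.

\begin{lem}\label{symmetric}
We have $j(x,y)=j(y,x)$ almost everywhere on $U\times U$.
\end{lem}
\begin{proof}
Consider $\Phi=d^2/2$ in a product of two charts. For regular $x$, the differential $\partial_x\Phi(x,y)$ is the covector dual to $-\log_xy$, so it is Lipschitz in $y$. The measure $d\Hm(x)\,dw$ on the tangent bundle corresponds to the Lebesgue measure on the cotangent bundle of the chart. Hence
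\[j(x,y)\,d\Hm(x)\,d\Hm(y)=|\det\partial_y\partial_x\Phi|\,dx\,dy.\]
The same holds with $x$ and $y$ exchanged. Both mixed derivatives agree with the distributional ones, and these commute.
\end{proof}

\section{Projections to cube complexes.}

In this section, $\G$ acts geometrically on an $n$--dimensional $\CAT$ cube complex $X$ and on a proper geodesic space $Y$, with $\ell_Y\geq\ell_X$. We fix a vertex $v_0\in X$ and a point $o\in Y$.

\begin{lem}\label{chains}
There exists $C\geq0$ with $d_\infty(v_0,gv_0)\leq d(o,go)+C$ for all $g\in\G$.
\end{lem}
\begin{proof}
Let $\G o$ be $R$--dense. Following a geodesic from $o$ to $go$, we find elements $1=g_0,g_1,\dots,g_N=g$ with $N\leq d(o,go)+1$ and $d(g_io,g_jo)\leq|i-j|+2R$. Join each $g_jv_0$ to $g_{j+1}v_0$ by a shortest edge path. There is a finite set $\mathscr{E}$ of oriented edges, independent of $g$, such that the $j$--th path lies in $g_j\mathscr{E}$.

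Let $\h_1\supsetneq\dots\supsetneq\h_k$ contain $gv_0$ and not $v_0$. Let $e_i$ be the first edge of the concatenated path that enters $\h_i$, and say that it belongs to the $j_i$--th piece. Then $j_1\leq\dots\leq j_k$. We label the index $i$ by $g_{j_i}^{-1}e_i\in\mathscr{E}$.

If $i<i'$ have the same label, the element $f=g_{j_{i'}}g_{j_i}^{-1}$ takes $\h_i$ to $\h_{i'}$. Disjoint hyperplanes are at distance at least $1$, so iterating $f$ shows that
\[i'-i\leq\ell_X(f)\leq\ell_Y(f)\leq j_{i'}-j_i+2R.\]
Start at $i=1$, jump to the last index with the same label, advance by one, and repeat. There are at most $\#\mathscr{E}$ jumps, hence $k\leq N+(2R+1)\cdot\#\mathscr{E}$.
\end{proof}

\begin{prop}\label{projection}
There is an equivariant Lipschitz map $P\colon Y\to X$ such that $x_\h\circ P$ is $1$--Lipschitz for every halfspace $\h$.
\end{prop}
\begin{proof}
For a vertex $v\in\h$, set $s_\h(v)=k-\frac12$, where $k$ is the maximal length of a chain $\h=\h_1\supsetneq\dots\supsetneq\h_k\ni v$. For $v\notin\h$, set $s_\h(v)=-s_{\h^*}(v)$. Truncating and concatenating chains, we see that $|s_\h(v)-s_\h(w)|\leq d_\infty(v,w)$, and that $s_\h\geq s_\kk+1$ whenever $\kk\subsetneq\h$. Define
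\[\rho^+_\h(y)=\inf_{g\in\G}\big(s_\h(gv_0)+d(y,go)\big),\qquad\rho_\h=\tfrac12\big(\rho^+_\h-\rho^+_{\h^*}\big).\]
These functions are finite by Lemma~\ref{chains}. They are $1$--Lipschitz and satisfy
\[\rho_{g\h}(gy)=\rho_\h(y),\qquad\rho_{\h^*}=-\rho_\h,\qquad\rho_\h\geq\rho_\kk+1\ \text{ if }\kk\subsetneq\h.\]

Call a hyperplane \emph{active} at $y$ if its sides satisfy $|\rho_\h(y)|<\frac12$. Active hyperplanes are pairwise transverse, so there are at most $n$ of them. Choose a side of every hyperplane with $\rho_\h(y)>-\frac12$; there is freedom exactly at the active ones. Disjoint sides $\h,\kk$ of distinct hyperplanes satisfy $\rho_\h+\rho_\kk\leq-1$, and the values $\rho_\h(y)$ drop by at least $1$ at each step of a descending chain. Every such choice is therefore a DCC ultrafilter.

The resulting vertices span a cube. Let $P(y)$ be its point whose coordinate $x_\h$ is $\rho_\h(y)$ truncated at $\pm\frac12$. Along a geodesic of $Y$, at most $n$ coordinates have nonzero derivative at almost every time. Thus $P$ is $n$--Lipschitz for the $\ell^1$ metric on $X$, and hence for the $\CAT$ metric.
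\end{proof}

\begin{proof}[Proof of Theorem~A]
Apply Proposition~\ref{projection} to the universal covers. The map $P$ descends to a map $(M,g)\to M$ that is homotopic to the identity, hence surjective. On the preimage of an open $n$--cube, it has $n$ coordinates with gradients of norm at most $1$. Its Jacobian is at most $1$ by Hadamard's inequality, so each of these disjoint preimages has volume at least $1$.
\end{proof}

\section{Averaging over directions.}

Let $Y$ be as in Section~\ref{GCBA}, with a geometric action of $\G$. We consider a $\G$--invariant pseudo-metric $\delta$ on $Y$ such that
\[d-C\leq\delta\leq Ld\]
for some constants $C$ and $L$. We assume that, for almost every $x$, there is a seminorm on $T_xY$ with $\delta(x,y)=\|\log_xy\|_x+o(d(x,y))$. Let $\overline\delta(x)$ be the average of $\|\cdot\|_x$ over the unit sphere. The aim of this section is the following.

\begin{prop}\label{average}
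If $\overline\delta\leq1$ almost everywhere, then $\overline\delta=1$ almost everywhere.
\end{prop}

\subsection{The loss function.}

The \emph{loss} $c=d-\delta$ is at most $C$, and it satisfies
\begin{equation}\label{superadditive}
c(x,z)\geq c(x,y)+c(y,z)\quad\text{whenever }y\in[x,z].
\end{equation}
For a unit vector $v$ at a regular point $x$, set
\[u(v)=\sup\{c(x,z)\mid v_{xz}=v\}\in[0,C],\qquad a(v)=\tfrac12\big(u(v)-u(-v)\big).\]
The function $u$ is universally measurable, as its superlevel sets are projections of Borel sets. For distinct regular points, \eqref{superadditive} gives $u(v_{xy})\geq c(x,y)+u(-v_{yx})$. Adding the same inequality with $x$ and $y$ exchanged, we obtain
\[a(v_{xy})+a(v_{yx})\geq c(x,y).\]
A \emph{test function} is a compactly supported Lipschitz function $\chi\geq0$. Let $J$ be a symmetric measure on pairs at bounded distance, with bounded density with respect to $\Hm\times\Hm$. Integrating against $\frac12(\chi(x)+\chi(y))\,dJ$ yields
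\begin{equation}\label{pairs}
\int\big(\chi(y)-\chi(x)\big)\,a(v_{xy})\,dJ+2\int\chi(x)\,a(v_{xy})\,dJ\geq\int\chi(x)\,c(x,y)\,dJ.
\end{equation}

Let $V(x)\in T_xY$ be the average of $a(v)v$ over the unit sphere. This is a bounded, $\G$--invariant vector field. We will show that the functional
\[\Lambda(\chi)=\int\Big(\langle\nabla\chi,V\rangle-(1-\overline\delta)\chi\Big)\,d\Hm\]
is nonnegative on test functions. Below, $\kappa_r$ is the integral of $|w|$ over the ball of radius $r$ in $\R^n$; it is a constant multiple of $r^{n+1}$.

\begin{lem}\label{regular part}
If the test function $\chi$ is supported in $U$, then $\Lambda(\chi)\geq0$.
\end{lem}
\begin{proof}
Take $r$ so small that $U$ contains the $2r$--neighbourhood of the support. Let $J$ have density $j(x,y)$ on pairs at distance less than $r$; it is symmetric by Lemma~\ref{symmetric}. For regular $x$ within $r$ of the support, Lemma~\ref{log injective} and the area formula show that $\log_x$ takes $j(x,\cdot)\Hm|_{B(x,r)}$ to the Lebesgue measure on the ball of radius $r$.

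As $a$ is odd, the second integral in \eqref{pairs} vanishes. By dominated convergence, the remaining terms read $\kappa_r\Lambda(\chi)\geq o(r^{n+1})$. Let $r\to0$.
\end{proof}

\subsection{Singular points.}

We now allow the support to meet $S$. The weights in the next proof are the transition probabilities of \cite{BB}.

\begin{lem}\label{book}
Suppose that $T_pY$ is a book and set $\chi_r=\max\{0,1-d(p,\cdot)/r\}$. Then $\liminf_{r\to0}r^{1-n}\Lambda(\chi_r)\geq0$.
\end{lem}
\begin{proof}
We measure distances, gradients and volumes in the metric $d/r$, leaving the functions $a$ and $c$ unchanged. Then $r^{1-n}\Lambda(\chi_r)=I_r+O(r)$, where $I_r=\int\langle\nabla\chi_r,V\rangle\,d\Hm$. Use $\log_p$ to assign each point to one of the $q$ pages, assigning the spine to the first. Set $k(x,y)=1$ for points on the same page and $k(x,y)=\frac1{q-1}$ otherwise. Fix a small $s>0$, and let $J$ have density $k$ on pairs at distance less than $s$.

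Suppose that regular points $x_r$ converge to a point $x$ of the book that is not on the spine. We claim that the image of $k(x_r,\cdot)\Hm|_{B(x_r,s)}$ under $\log_{x_r}$ converges \emph{in total variation} to the Lebesgue measure on the ball of radius $s$. In the book, $\log_x$ maps the page of $x$ isometrically to a halfspace, and each of the other $q-1$ pages isometrically to the opposite halfspace. It is thus enough to treat one page $E$ at a time. As $\log_{x_r}$ is $1$--Lipschitz, the image of $\Hm$ on the corresponding part of $B(x_r,s)$ dominates the Lebesgue measure on the image of that part. By Lemma~\ref{logs converge}, this image covers all but $o(1)$ of $\log_x(E\cap B(x,s))$. The total masses converge by (c), and the claim follows.

Neighbourhoods of the spine have small measure by (c). Hence the second integral in \eqref{pairs} is $o(1)$ as $r\to0$, again because $a$ is odd. The right-hand side is $O(r)$.

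In the first integral, we replace $\chi_r(y)-\chi_r(x)$ with $\langle\nabla\chi_r(x),\log_xy\rangle$. By the claim, the result is $\kappa_sI_r+o(1)$. By Lemma~\ref{logs converge}, the error in this replacement can be estimated in the book, up to $o(1)$. There it is $O(s^{3/2})$ pointwise if $x$ is at least $\sqrt s$ away from the spine and the unit sphere. The other relevant points $x$ have measure $O(\sqrt s)$, and there the error is $O(s)$. We conclude that $\kappa_s\liminf I_r\geq-O(s^{n+3/2})$. Let $s\to0$.
\end{proof}

\begin{lem}\label{positive}
We have $\Lambda(\chi)\geq0$ for every test function $\chi$.
\end{lem}
\begin{proof}
Cover the compact set $S\cap\operatorname{supp}\chi$ with finitely many small open balls $B(p_i,r_i)$. Let $\psi_i$ be a $\frac1{r_i}$--Lipschitz cutoff equal to $1$ on $B(p_i,r_i)$ and to $0$ outside $B(p_i,2r_i)$, and set $\psi=\max\psi_i$. Lemma~\ref{regular part} applies to $(1-\psi)\chi$, so
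\[\Lambda(\chi)\geq\Lambda(\psi\chi)\geq-C_1\sum\chi(p_i)r_i^{n-1}-O\Big(\sum r_i^n\Big),\]
with $C_1$ independent of $\chi$. Choosing finer and finer efficient covers, we obtain $\Lambda(\chi)\geq-C_2\int_S\chi\,d\Hm^{n-1}$. By the Riesz theorem, $\Lambda=\lambda^+-\lambda^-$ for mutually singular Radon measures with $\lambda^-\leq C_2\Hm^{n-1}|_S$.

Suppose that $\lambda^-\neq0$. There are then $\theta>0$ and a compact set $K\subseteq S$ with $\Hm^{n-1}(K)>0$, $\lambda^+(K)=0$ and $\lambda^-\geq\theta\Hm^{n-1}$ on $K$. By the density theorems \cite[2.10.19]{Fed}, $\Hm^{n-1}$--almost every $p\in K$ satisfies
\[\lambda^+(B(p,r))=o(r^{n-1}),\qquad\limsup_{r\to0}r^{1-n}\lambda^-(B(p,r/2))>0.\]
By (b), we can take such a point where $T_pY$ is a book. As $\chi_r\geq\frac12$ on $B(p,r/2)$, this contradicts Lemma~\ref{book}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{average}]
Pick a test function $\chi$ whose $\G$--translates sum to $1$. As $V$ is invariant,
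\[\int\langle\nabla\chi,V\rangle=\sum_{g\in\G}\int(\chi\circ g)\langle\nabla\chi,V\rangle=\int\chi\Big\langle\nabla\sum_{g\in\G}\chi\circ g^{-1},V\Big\rangle=0.\]
Lemma~\ref{positive} now gives $\int(1-\overline\delta)\chi\leq0$. The function $1-\overline\delta$ is nonnegative and invariant, so it vanishes almost everywhere.
\end{proof}

\section{The isometry.}

We now assume the hypotheses of the Main Theorem. Let $P\colon Y\to X$ be given by Proposition~\ref{projection} and set $\delta(x,y)=d(P(x),P(y))$.

As $X$ is irreducible and geodesically complete, $\G$ contains a rank-one isometry of $X$ \cite[Corollary~B]{CS}. For axes, being rank one, Morse and contracting are equivalent \cite{ChS}, so this element is also rank one on $Y$. Since $X\not\simeq\R$, the group $\G$ is not virtually cyclic. We will use two consequences. First, $\G$ acts minimally on its limit set $\partial Y$ \cite{Ham09}. Second, two actions with independent contracting elements and the same marked length spectrum have orbit metrics at bounded difference \cite{WXY}. Thus $d-\delta$ is bounded.

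\begin{lem}\label{infinitesimal}
For almost every $x\in Y$, we have $\delta(x,y)=d(x,y)+o(d(x,y))$.
\end{lem}
\begin{proof}
If $y$ is close to $x$, the points $P(x)$ and $P(y)$ lie in a common cube. For almost every $x$, we then have $\delta(x,y)=\|\log_xy\|_x+o(d(x,y))$ with
\[\|w\|_x^2=\sum\langle\nabla(x_\h\circ P)(x),w\rangle^2,\]
where the sum has one term for each hyperplane. All these gradients have norm at most $1$. Each vanishes where its coordinate takes an extreme value, so at most $n$ of them are nonzero. As $T_xY\simeq\R^n$, the average of $\|\cdot\|_x^2$ over the unit sphere is at most $1$.

By the Cauchy--Schwarz inequality, $\overline\delta(x)\leq1$, with equality only if $\|v\|_x=1$ for all unit vectors $v$. Proposition~\ref{average} concludes the proof.
\end{proof}

Geodesics of $Y$ might run inside the exceptional null set, so the next step is not immediate.

\begin{lem}\label{short}
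We have $\delta\leq d$.
\end{lem}
\begin{proof}
We rescale $\delta$ along with $d$. By the Arzel\`a--Ascoli theorem, blow-ups then carry limit pseudo-metrics, still denoted by $\delta$. A blow-up of a blow-up is again a blow-up.

Suppose that the lemma fails. By metric differentiability \cite{Kir}, some geodesic has a point where its $\delta$--speed is $\sigma>1$. Blowing up there, we obtain a cone with a line through the apex on which $\delta=\sigma d$. Blowing up at another point of this line, we obtain a product $\R\times W$ with $\delta=\sigma d$ on some $\R\times\{w_0\}$. By (c), a parallel line $\R\times\{w\}$ consists of regular points. The function $\delta-\sigma d$ is bounded on it, so it too has a point of $\delta$--speed greater than $1$. A third blow-up yields rescalings $Y_k\to\R^n$ and points $x,y\in\R^n$ with $\delta(x,y)>|x-y|$.

Choose regular points $x_k\to x$, and let $N$ be the null set where Lemma~\ref{infinitesimal} fails. Its image under $\log_{x_k}$ is null. Hence, for almost every direction at $x_k$, all geodesics with that initial direction avoid $N$ at almost all times, and $\delta\leq d$ along them. By Lemma~\ref{logs converge}, such geodesics contain points $y_k\to y$. This gives $\delta(x,y)\leq|x-y|$, a contradiction.
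\end{proof}

\begin{proof}[Proof of the Main Theorem]
The loss $c=d-\delta$ is nonnegative and bounded. Suppose that $m=\sup c>0$, and pick $x,y$ with $c(x,y)>m/2$. Set $t=d(x,y)$. Let $O\subseteq\partial Y$ be the set of endpoints of rays $\gamma$ based at $x$ with $c(x,\gamma(t))>m/2$. It is open and nonempty.

Let $g\in\G$ be a hyperbolic element whose axes have endpoints $g^\pm$. By minimality, both endpoints have a translate in $O$. There are thus points $x_\pm\in\G x$ such that the ray from $x_\pm$ to $g^\pm$ loses more than $m/2$ on its initial segment of length $t$. As $k\to\infty$, the segments $[x_+,g^kx_-]$ and $[x_-,g^{-k}x_+]$ converge to these two rays. They are translates of each other, so $[x_+,g^kx_-]$ eventually loses more than $m/2$ near each of its ends. By \eqref{superadditive}, we get $c(x_+,g^kx_-)>m$, which is absurd.

Hence $P$ is an isometric embedding. Its image is closed, convex and coarsely dense. If it missed a point $z$, we could extend the shortest segment from $P(Y)$ to $z$ to a ray, along which the distance from $P(Y)$ would be unbounded. So $P$ is surjective.
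\end{proof}

\section{M\"obius bijections between visual boundaries.}

This section contains the proof of Theorem~B and does not rely on the previous three. In a visibility space, choose a Busemann function $b_\xi$ for each boundary point and set
\[[\xi,\eta]=\min(b_\xi+b_\eta)\]
for $\xi\neq\eta$. The minimum is attained on every line from $\xi$ to $\eta$. When both functions vanish at a basepoint, $-\frac12[\xi,\eta]$ is the Gromov product there. The \emph{cross ratio} of four distinct points is
\[\Cr(\xi,\eta,\zeta,\omega)=\tfrac12\big([\xi,\omega]+[\eta,\zeta]-[\xi,\zeta]-[\eta,\omega]\big).\]

Let $f\colon\partial X\to\partial Y$ be as in Theorem~B; we use it to identify the two boundaries. They have at least three points, as $X\not\simeq\R$. Set $D=[\cdot,\cdot]_Y-[\cdot,\cdot]_X$. The quantity $\frac12(D(\xi,\eta)+D(\xi,\zeta)-D(\eta,\zeta))$ depends only on $\xi$. Subtracting it from $b_\xi$ on $Y$, we can assume that $D=0$. By geodesic completeness, both spaces satisfy
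\begin{equation}\label{distance}
d(x,y)=\max_\xi\big(b_\xi(x)-b_\xi(y)\big).
\end{equation}

\begin{lem}\label{vertices}
For each vertex $v\in X$, there is a point $F(v)\in Y$ such that $b_\zeta(F(v))=b_\zeta(v)$ for all $\zeta$.
\end{lem}
\begin{proof}
Let $e$ and $e'$ be edges at distance at least $4$ in $\lk(v)$, and extend them to rays with endpoints $\xi$ and $\eta$. Any direction at $v$ lies in a simplex $\tau$ of the spherical link. One of the two edges, say $e$, is neither a vertex of $\tau$ nor adjacent to one. The open $\frac\pi2$--ball about $e$ is its open star, while the open $\frac\pi2$--neighbourhood of $\tau$ lies in the open stars of the vertices of $\tau$. These sets are disjoint. Thus every direction makes an angle $\pi$ with $e$ or with $e'$.

In particular, $v$ lies on a line from $\xi$ to $\eta$. Choose a line in $Y$ with these endpoints, and let $y$ be its point with $b_\xi(y)=b_\xi(v)$. Then also $b_\eta(y)=b_\eta(v)$. Every $\zeta$ is joined through $v$ to $\xi$ or to $\eta$. In the first case,
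\[b_\zeta(y)\geq[\xi,\zeta]-b_\xi(y)=b_\zeta(v),\]
and the second case is identical. Now extend the ray from $y$ to $\zeta$ to a line, with other endpoint $\zeta'$. We have
\[b_\zeta(y)+b_{\zeta'}(y)=[\zeta,\zeta']\leq b_\zeta(v)+b_{\zeta'}(v).\]
Along with the previous inequality for $\zeta$ and $\zeta'$, this gives $b_\zeta(y)=b_\zeta(v)$.
\end{proof}

The following fact is standard; we include a proof.

\begin{lem}\label{flat cubes}
An isometric embedding $F$ of the vertices of a Euclidean unit cube into a complete $\CAT$ space extends uniquely to an isometric embedding of the cube.
\end{lem}
\begin{proof}
Uniqueness follows from uniqueness of geodesics. By induction, $F$ extends to two opposite facets $A$ and $A+e$. The function
\[\phi(x,z)=d\big(F(x),F(z+e)\big)^2-|x-z|^2-1\]
on $A\times A$ is convex in each variable and vanishes on pairs of vertices, so $\phi\leq0$. Two opposite vertices of $A$ and their translates by $e$ give equality in the quadrilateral inequality, hence their images span a flat rectangle \cite{BN}. Thus $\phi$ vanishes at the centre of $A\times A$, and convexity forces $\phi\equiv0$. The Sandwich Lemma \cite[II.2.12]{BH} now provides the extension.
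\end{proof}

\begin{proof}[Proof of Theorem~B]
By \eqref{distance}, the map $F$ of Lemma~\ref{vertices} is isometric on vertices. Lemma~\ref{flat cubes} extends it to a $1$--Lipschitz map $F\colon X\to Y$, which is then isometric on every geodesic between two vertices.

Such geodesics pass arbitrarily close to any two given points $x,x'$. Indeed, extend $[x,x']$ far beyond $x'$ and pick a vertex $v$ within $\sqrt{\dim X}$ of the new endpoint. Then extend $[v,x]$ much farther beyond $x$ and pick a nearby vertex $v'$. By convexity of the metric, $[v,v']$ is as required. So $F$ is an isometric embedding.

The difference $b_\zeta\circ F-b_\zeta$ vanishes on vertices, hence it is bounded. By convexity, $b_\zeta$ then decreases at unit speed along the image of any ray to $\zeta$, so $F$ induces $f$. If $F$ missed a point, the shortest segment from $F(X)$ to this point would extend to a ray whose endpoint is not in $f(\partial X)$. Hence $F$ is surjective.

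Finally, any isometry $G$ inducing $f$ satisfies $b_\xi\circ G=b_\xi+t_\xi$, for constants with $t_\xi+t_\eta=0$ whenever $\xi\neq\eta$. As there are at least three boundary points, these constants vanish, and $G=F$ by \eqref{distance}.
\end{proof}

\end{document}
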